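\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bs}{\backslash}

\title[Rigidity of complex hyperbolic lattices in large codimension]{Equivariant Maps between Balls, and Rigidity of Complex Hyperbolic Lattices in Large Codimension}
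\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study representations of cocompact lattices of $\PU(n,1)$ in $\PU(m,1)$. A well-known conjecture says that for $n\ge 2$ a convex cocompact representation preserves a totally geodesic copy of complex hyperbolic $n$-space. By work of Cao--Mok and Yue, it holds for $m\le 2n-1$. We prove it for all sufficiently large $n$ and all $m\le \exp(n^{1/13})$. The lattice is arbitrary, and the representation only needs to be discrete and faithful. In the same range, we show that an equivariant holomorphic map between balls is either a totally geodesic embedding or has Toledo invariant exponentially small in $n$. As an application, proper holomorphic maps between such balls with a cocompact lattice of symmetries are linear up to automorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

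\section{Introduction}
A basic question about lattices in $\PU(n,1)$ is how much of Margulis superrigidity holds for them. Real hyperbolic lattices can often be bent inside a hyperbolic space of larger dimension, which produces quasi-Fuchsian groups. For lattices acting on the unit ball $\BB^n\subset\CC^n$, no such groups are expected when $n\ge2$; see \cite[Conjecture 1.4]{HPS}.

\begin{conj}\label{conjecture}
Let $n\ge 2$, let $\Gamma\subset\PU(n,1)$ be a cocompact lattice, and let $\rho\colon\Gamma\to\PU(m,1)$ be convex cocompact. Then $\rho(\Gamma)$ preserves a totally geodesic copy of $\BB^n$ in $\BB^m$.
\end{conj}

Several lines of work bear on this conjecture. Goldman and Millson \cite{GM} proved local rigidity of the standard representation, and Corlette \cite{Cor} proved rigidity of maximal representations. Siu \cite{Siu2} asked whether holomorphic embeddings between compact ball quotients of dimension at least two are totally geodesic. Cao and Mok \cite{CM} proved this for immersions with $m\le 2n-1$, and Yue \cite{Yue} used their work to prove Conjecture \ref{conjecture} for $m\le 2n-1$. For larger $m$, the known results put an extra hypothesis on the equivariant holomorphic map. It is assumed to be rational in \cite{DX}, of class $C^2$ up to the boundary in \cite{GWZ}, H\"older of exponent greater than $1/2$ in \cite{HPS}, and an immersion whose normal bundle is a sum of line bundles in \cite{Du}.

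Our aim is to go beyond $m=2n-1$ without such a hypothesis. Let $\omega_n=-\sqrt{-1}\,\partial\bar\partial\log(1-|z|^2)$ be the K\"ahler form of $\BB^n$. Suppose $\Gamma$ is torsion-free, $X=\Gamma\bs\BB^n$, and $f\colon\BB^n\to\BB^m$ is holomorphic and equivariant for a homomorphism $\rho\colon\Gamma\to\PU(m,1)$. The normalized \emph{Toledo invariant} is
\[
\tau=\frac{\int_X f^*\omega_m\wedge\omega_n^{n-1}}{\int_X\omega_n^n}.
\]
It lies in $[0,1]$ by the Schwarz lemma. The next two examples show what a rigidity theorem has to avoid.

\begin{ex}[Mostow, Toledo, Deroin--March\'e]
There are surjective holomorphic maps between compact ball quotients of dimension $2$ that are not coverings \cite{Mos,Tol}. There is also a surjective holomorphic map from dimension $3$ to dimension $2$ \cite{DM}. In these examples $0<\tau<1$, and $\rho$ is not faithful.
\end{ex}

\begin{ex}[Calabi, Monod]\label{example: monod}
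For $0<\tau<1$, the kernel $1-(1-\langle z,w\rangle)^\tau$ is positive semidefinite. It defines a holomorphic map $f$ from $\BB^n$ to the unit ball of a Hilbert space with $f^*\omega_\infty=\tau\omega_n$; see \cite{Cal}. This map is a quasi-isometric embedding, equivariant under all of $\PU(n,1)$; see \cite{Mon}. So Conjecture \ref{conjecture} fails for $m=\infty$.
\end{ex}

\begin{defn}
A map $\BB^n\to\BB^m$ is \emph{standard} if it becomes $z\mapsto(z,0)$ after composition with holomorphic automorphisms of the two balls.
\end{defn}

Our main result is the following.

\begin{thm}\label{theorem: main}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$ and $m\le\exp(n^{1/13})$. Let $\Gamma\subset\PU(n,1)$ be a cocompact lattice, and let $\rho\colon\Gamma\to\PU(m,1)$ have finite kernel and discrete image. Then there is a $\rho$-equivariant totally geodesic isometric embedding $\BB^n\to\BB^m$, which is holomorphic or antiholomorphic. In particular, Conjecture \ref{conjecture} holds for such $n$ and $m$.
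\end{thm}

\begin{cor}\label{corollary: maps}
Let $n\ge n_0$ and $m\le\exp(n^{1/13})$.
\begin{enumerate}[(i)]
\item Let $f\colon\BB^n\to\BB^m$ be proper and holomorphic. Suppose that for each $\gamma$ in some cocompact lattice there is $\alpha\in\PU(m,1)$ with $f\circ\gamma=\alpha\circ f$. Then $f$ is standard.
\item A $\pi_1$-injective holomorphic map from a compact complex hyperbolic $n$-manifold to a complete complex hyperbolic $m$-manifold is a totally geodesic immersion.
\end{enumerate}
\end{cor}

Both statements come from a dichotomy in which $\rho$ need not be discrete or faithful.

\begin{thm}\label{theorem: dichotomy}
There are absolute constants $n_0$ and $c>0$ such that the following holds for $n\ge n_0$ and $m\le\exp(n^{1/13})$. If a holomorphic map $f\colon\BB^n\to\BB^m$ is equivariant for a torsion-free cocompact lattice, then either $f$ is standard or $\tau\le e^{-cn}$.
\end{thm}

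The constant $n_0$ is effective but very large, and the exponent $1/13$ is not optimized. We do not settle Conjecture \ref{conjecture} for small $n$, or for $m>\exp(n^{1/13})$. Nor do we decide whether the second case of Theorem \ref{theorem: dichotomy} contains nonconstant maps. For this reason Siu's question is answered only for $\pi_1$-injective maps.

The proof has three steps. First, for every $m$, the form $f^*\omega_m$ is exponentially close to $\tau\omega_n$ in $L^2$; see Theorem \ref{theorem: homothety}. The reason is that the second moment of the diastasis of $f$ is an even function with a positive spectral expansion. Combining such a symmetry with positivity is the method of the conformal bootstrap, which was brought to spectral geometry in \cite{BH,KMP}. Our use of a factor $\sin^2(\pi s)$ is in the spirit of the analytic functionals of \cite{Maz}.

Second, the Taylor coefficients of $|f|^2$ are Hermitian forms of rank at most $m$, while in Example \ref{example: monod} they have full rank. So $\tau$ is exponentially close to $0$ or $1$; see Proposition \ref{proposition: zero or one}. Rank arguments of this kind go back to Calabi \cite{Cal} and are common in the study of maps between balls \cite{Hua}.

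Third, $\tau$ cannot be very close to $1$ unless it equals $1$; see Proposition \ref{proposition: gap}. As in \cite{CM}, we study the semipositive form $\omega_n-f^*\omega_m$. The pairing between two consecutive Taylor coefficients of $|f|^2$ is nonnegative. We show that in high degree the nonconstant part of this form contributes negatively to it. The nonconstant part is then too small to be compatible with the rank bound.

The notation is fixed in \S\ref{section: toledo}. The three steps are carried out in \S\ref{section: homothety}, \S\ref{section: taylor} and \S\ref{section: main}. In \S\ref{section: discrete} we show that $\tau\ge n/m$ for a discrete faithful representation, and deduce Theorem \ref{theorem: main} and Corollary \ref{corollary: maps}.

\section{Toledo Invariant and Diastasis}\label{section: toledo}
In this section we set up the averages used in the rest of the paper. The letters $C,c$ denote positive absolute constants, which may change from line to line. The constants in $O(\cdot)$ are also absolute. We always assume that $n$ exceeds a suitable absolute constant. We write $(a)_j=a(a+1)\cdots(a+j-1)$.

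\subsection{Averages}
Let $G=\PU(n,1)$. The distance on $\BB^n$ is normalized by $d(0,z)=\operatorname{artanh}|z|$. Put $\partial_j=\partial/\partial z_j$, $\Delta_0=\sum\partial_j\bar\partial_j$ and $\calE=\sum z_j\partial_j$. The invariant Laplacian and Calabi's diastasis are
\[
\Delta=(1-|z|^2)(\Delta_0-\calE\bar\calE),\qquad
D(x,y)=\log\frac{|1-\langle x,y\rangle|^2}{(1-|x|^2)(1-|y|^2)}=\log\cosh^2d(x,y).
\]
The function $D(x,\cdot)$ is a potential for $\omega=\omega_n$, and $2d-2\log2\le D\le 2d$. We collect our hypotheses as follows.

\begin{cond}\label{condition}
\begin{enumerate}[(i)]
\item $\Gamma\subset G$ is a torsion-free cocompact lattice, and $X=\Gamma\bs\BB^n$;
\item $f\colon\BB^n\to\BB^m$ is holomorphic and equivariant for $\rho\colon\Gamma\to\PU(m,1)$;
\item $m\le\exp(n^{1/13})$.
\end{enumerate}
\end{cond}

Items (i) and (ii) are assumed until the end of \S\ref{section: main}. Item (iii) is assumed in \S\ref{section: taylor} and \S\ref{section: main}.

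Let $\EE$ be the mean over $\Gamma\bs G$, or over $X$, for the invariant probability measure. Let $\Var$ be the variance. Suppose $\Psi(x,y)$ is smooth and invariant under the diagonal action of $\Gamma$. The mean of $\Psi(gx,gy)$ over $g\in\Gamma\bs G$ is then a smooth function of $t=D(x,y)\ge0$, which we denote by $[\Psi](t)$. The formula for $\Delta$ gives
\begin{equation}\label{equation: radial}
[\Delta_x\Psi]=[\Delta_y\Psi]=\calD[\Psi],\qquad \calD=(1-e^{-t})\frac{d^2}{dt^2}+n\frac{d}{dt}.
\end{equation}

\subsection{Normalized Maps}
Put $\eta=f^*\omega_m$, $u=\tr\eta$ and $D_f(x,y)=D(f(x),f(y))$. Traces and eigenvalues are taken with respect to $\omega$, and $|\eta|^2$ is the sum of the squares of the eigenvalues. We have $0\le\eta\le\omega$ and $\EE u=n\tau$.

For $g\in G$, let $f_g=\alpha\circ f\circ g$, where $\alpha\in\PU(m,1)$ is chosen so that $f_g(0)=0$. Let $f_{g,j}$ be the homogeneous part of $f_g$ of degree $j$, and put
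\[
M_j=|f_{g,j}|^2 .
\]
This is a polynomial in $z,\bar z$ of bidegree $(j,j)$, and it depends only on the coset $\Gamma g$. For $\zeta$ in the unit sphere $S$, the mean of $|f_g|^2$ on the circle $\{a\zeta:|a|=r\}$ is $\sum M_j(\zeta)r^{2j}$. Hence
\begin{equation}\label{equation: parseval}
\sum_{j\ge1}M_j(\zeta)\le1 .
\end{equation}
Note also that $D_f(g0,gz)=-\log(1-|f_g(z)|^2)$.

\begin{lem}\label{lemma: first moment}
We have $[D_f](t)=\tau t$. If $\tau=1$, then $f$ is standard.
\end{lem}
\begin{proof}
Since $\Delta_yD_f=u(y)$, the function $[D_f]-\tau t$ is killed by $\calD$. Its derivative is therefore a multiple of $(e^t-1)^{-n}$. The function is smooth and vanishes at $t=0$, so it is zero. If $\tau=1$, then $\eta=\omega$, so $M_1=1$ on $S$. By \eqref{equation: parseval}, $f_g$ is a linear isometry.
\end{proof}

\section{Almost Homothety}\label{section: homothety}
In this section we prove the following estimate, in which $m$ is arbitrary.

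\begin{thm}\label{theorem: homothety}
We have $\EE|\eta-\tau\omega|^2\le Ce^{-cn}$. Moreover, $[(D_f-\tau D)^2](t)\le Ce^{-cn}$ for $0\le t\le 1/2$.
\end{thm}

\subsection{The Second Moment}
Following \cite{Cal}, define a holomorphic map from $\BB^m$ to a Hilbert space $\mathscr H$ by $\iota(p)=\bigoplus_{j\ge1}p^{\otimes j}/\sqrt j$. We take $\mathscr H$ to be the closed span of the image. Then
\[
\langle\iota(p),\iota(q)\rangle=-\log(1-\langle p,q\rangle),\qquad \|\iota(p)-\iota(q)\|^2=D(p,q).
\]
The function $\langle\iota(p_1)-\iota(p_2),\iota(p_3)-\iota(p_4)\rangle$ is the extension of $D$ that is holomorphic in $(p_1,p_2)$ and antiholomorphic in $(p_3,p_4)$, so it is invariant under $\PU(m,1)$. Put $F=\iota\circ f$. It follows that there is a unitary representation $\pi$ of $\Gamma$ on $\mathscr H$ with $F(\gamma x)-F(\gamma y)=\pi(\gamma)(F(x)-F(y))$. We study
\[
Q(t)=[D_f^2](t)=\bigl[\|F(x)-F(y)\|^4\bigr](t).
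\]

\begin{lem}\label{lemma: even}
The function $Q$ extends to an even real analytic function on $\RR$. It satisfies $Q(0)=0$ and $Q(t)\le Q''(0)(t+1)^4$ for $t\ge0$.
\end{lem}
\begin{proof}
Identify the unit disk with $\BB^n\cap\CC e_1$. For four points of this disk, put
\begin{align*}
\Theta&=\EE\bigl(\langle F(ga_1)-F(ga_2),F(ga_3)-F(ga_4)\rangle^2\bigr),\\
T&=\log(1-a_1\bar a_4)+\log(1-a_2\bar a_3)-\log(1-a_1\bar a_3)-\log(1-a_2\bar a_4).
\end{align*}
Both functions are holomorphic in $(a_1,a_2)$ and antiholomorphic in $(a_3,a_4)$. The function $\Theta(a,0,a,0)$ is rotation invariant, so it is a convergent power series in $|a|^2=1-e^{-t}$. Thus $Q$ is real analytic on $[0,\infty)$, including at $0$.

We have $\Theta=Q\circ T$ when $(a_3,a_4)=(a_1,a_2)$, and hence on a full neighborhood of the origin. Exchanging $a_3$ and $a_4$ fixes $\Theta$ and changes the sign of $T$. So the Taylor series of $Q$ at $0$ is even, which gives the extension.

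Let $a_0$ be the mean of $\|dF(v)\|^4$ over the unit tangent bundle of $X$. Since $D\sim d^2$ for small $d$, we have $Q''(0)=2a_0$. Jensen's inequality along geodesics and invariance under the geodesic flow give $Q(t)\le a_0d^4$, where $t=\log\cosh^2d$. Finally, $d\le t+1$.
\end{proof}

Let $F_i(x)$ be the derivatives of $F$ in a unitary frame at $x$. Put $A(x)=\sum_iF_i(x)\otimes\overline{F_i(x)}$. This is a smooth section of the flat unitary bundle on $X$ with fiber $\mathscr H\otimes\overline{\mathscr H}$, and
\[
\langle A(x),A(y)\rangle=\sum_{i,j}|\langle F_i(x),F_j(y)\rangle|^2,\qquad\|A\|^2=|\eta|^2 .
\]
Convolution with the heat kernel of $\BB^n$ defines a self-adjoint contraction semigroup $e^{r\Delta}$ on the $L^2$ sections. Its generator is $\Delta$ on smooth sections. Let $\nu_A$ and $\nu_u$ be the spectral measures of $A$ and $u$ for $-\Delta$, and put $\nu=\nu_u+\nu_A$. These are positive measures on $[0,\infty)$, all of whose moments are finite.

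Write $\lambda=s(n-s)$, taking $0\le s\le n/2$ when $\lambda\le n^2/4$. Define
\begin{gather*}
\Phi_\lambda(x)={}_2F_1(s+1,n+1-s;n+2;x)=\sum_{j\ge0}a_j(\lambda)x^j,\qquad
a_j(\lambda)=\frac{\prod_{i=1}^j(\lambda+i(n+i))}{(n+2)_j\,j!},\\
h_\lambda(t)=e^t\,\Phi_\lambda(1-e^t).
\end{gather*}

\begin{lem}\label{lemma: spectral}
As formal power series in $t$, integrated term by term,
\[
Q''=\frac{2}{n(n+1)}\int h_\lambda\,d\nu(\lambda).
\]
\end{lem}
\begin{proof}
Put $v=F(x)-F(y)$. Since $v\otimes v$ is holomorphic in $x$ and $y$,
\[
\Delta_x\Delta_y\|v\otimes v\|^2=\sum_{i,j}\|F_i(x)\otimes F_j(y)+F_j(y)\otimes F_i(x)\|^2=2u(x)u(y)+2\langle A(x),A(y)\rangle .
\]
By \eqref{equation: radial}, $\calD^{j+2}Q(0)=2\int(-\lambda)^jd\nu$ for $j\ge0$. Also $Q(0)=\calD Q(0)=0$. These numbers determine the Taylor series of $Q$, because $\calD t^j=j(n+j-1)t^{j-1}+\cdots$.

The function $\varphi_\lambda(t)={}_2F_1(s,n-s;n;1-e^t)$ satisfies $\calD\varphi_\lambda=-\lambda\varphi_\lambda$. Differentiating and using Euler's transformation, we find
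\[
\varphi_\lambda'=-\frac\lambda n\,{}_2F_1(s,n-s;n+1;1-e^t),\qquad \varphi_\lambda''=\frac{\lambda^2}{n(n+1)}h_\lambda .
\]
So the Taylor coefficients of $Q_\lambda=(\varphi_\lambda-1+\lambda t/n)/\lambda^2$ are polynomials in $\lambda$. We have $Q_\lambda(0)=\calD Q_\lambda(0)=0$ and $\calD^{j+2}Q_\lambda(0)=(-\lambda)^j$. Hence $Q=2\int Q_\lambda\,d\nu$ as formal series.
\end{proof}

\subsection{An Estimate for Even Functions}
Let $I=[0,(2n-1)/4]$ be the interval of those $\lambda$ with $0\le s\le1/2$.

\begin{prop}\label{proposition: even}
Let $\mu$ be a probability measure on $[0,\infty)$ with all moments finite. Let $q$ be an even real analytic function on $\RR$ with $q(0)=0$ and $q(t)\le(t+1)^4$ for $t\ge0$. Suppose that $h=q''$ has Taylor series $\int h_\lambda\,d\mu$. Then
\[
\int_I\lambda\,d\mu\le Ce^{-cn},\qquad h(t)=\frac{n+1}{n}\mu(I)+O(e^{-cn})\quad\text{for }0\le t\le 1/2 .
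\]
\end{prop}
\begin{proof}
Fix $\xi_0=e^{-17}$ and $\delta=e^{-123}$. For $0\le s\le n/2$, let $P_s$ be the probability measure on $[0,1]$ with density proportional to $\xi^s(1-\xi)^{n-s}$. Its $j$-th moment is $(s+1)_j/(n+2)_j$. Euler's integral gives
\begin{equation}\label{equation: euler}
\Phi_\lambda(x)=\int(1-x+x\xi)^{-s-1}dP_s,\qquad h_\lambda(t)=e^{-st}\int(1-\xi+\xi e^{-t})^{-s-1}dP_s .
\end{equation}

\emph{Step 1: large eigenvalues.} Regard $e^{-t}h(t)$ as a function $\Phi$ of $x=1-e^t$. It is real analytic on $(-\infty,1)$, and its Taylor coefficients $\int a_j\,d\mu$ are nonnegative. By Pringsheim's theorem, $\Phi=\int\Phi_\lambda\,d\mu$ converges for $|x|<1$. In particular, $h\ge0$ on $(-\infty,0]$. Since $|1-e^t|\le2/3$ for complex $|t|\le1/2$, we also have $h=\int h_\lambda\,d\mu$ on that disk.

Put $t_0=\log(1/\delta)$. On $[-t_0-2,-t_0]$ we have $h\ge e^{-2}\delta\,\Phi(1-\delta)$. Integrating twice gives
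\[
2e^{-2}\delta\,\Phi(1-\delta)\le q(-t_0-2)\le(t_0+3)^4 ,
\]
so $\Phi(1-\delta)\le C$.

For $\lambda'>\lambda$, the quotient $a_j(\lambda')/a_j(\lambda)$ increases with $j$. Hence $\Phi_\lambda(2/3)/\Phi_\lambda(1-\delta)$ decreases with $\lambda$. At $s=\delta n$, the mean of $P_s$ is at most $2\delta$. There \eqref{equation: euler} and Jensen's inequality give $\Phi_\lambda(2/3)\le3^{s+1}$ and $\Phi_\lambda(1-\delta)\ge(3\delta)^{-s-1}$. Let $J$ be the interval of those $\lambda$ with $0\le s\le\delta n$. We obtain
\begin{equation}\label{equation: tail}
\int_{\lambda\notin J}|h_\lambda(t)|\,d\mu\le C(9\delta)^{\delta n}\le Ce^{-120\delta n}\qquad(|t|\le1/2).
\end{equation}

\emph{Step 2: analytic continuation.} For $\lambda\in J$, put
\[
\kappa_\lambda(w)=\int_0^{\xi_0}(1-\xi+\xi w)^{-s-1}dP_s,\qquad \tilde h(t)=\int_Je^{-st}\kappa_\lambda(e^{-t})\,d\mu .
\]
For $|w|\le e^{16}$ and $\xi\le\xi_0$, we have $|\xi(w-1)|<1/2$. So $\kappa_\lambda$ is holomorphic there and bounded by $2^{s+1}$. Hence $\tilde h$ is holomorphic for $|t|\le16$ and bounded by $2e^{17\delta n}$.

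Take $j=\lfloor\xi_0n/4\rfloor$. The $j$-th moment of $P_s$ is at most $((s+j)/n)^j\le(\xi_0/2)^j$. Thus
\begin{equation}\label{equation: beta tail}
P_s(\xi>\xi_0)\le2^{-j}\le Ce^{-122\delta n}.
\end{equation}
For $|t|\le1/2$, the quantity $e^{-st}(1-\xi+\xi e^{-t})^{-s-1}$ is bounded by $3e^{2\delta n}$. By \eqref{equation: tail} and \eqref{equation: beta tail}, $|h-\tilde h|\le Ce^{-120\delta n}$ on that disk. Since $h$ is even, the same bound holds there for $\tilde h(t)-\tilde h(-t)$. The three circles theorem for the radii $1/2$, $8$, $16$ has exponents $1/5$ and $4/5$. It gives
\begin{equation}\label{equation: almost even}
|\tilde h(t)-\tilde h(-t)|\le Ce^{-10\delta n}\qquad(|t|\le8).
\end{equation}

\emph{Step 3: $s$ is close to an integer.} For $s>0$, a primitive of $e^{-st}(1-\xi+\xi e^{-t})^{-s-1}$ is
\[
-\frac{e^{-st}(1-\xi+\xi e^{-t})^{-s}}{s(1-\xi)} .
\]
Therefore
\[
\int_0^{2\pi\sqrt{-1}}\bigl(\tilde h(t)-\tilde h(-t)\bigr)dt=\int_J\frac{4\sin^2(\pi s)}{s}\left(\int_0^{\xi_0}\frac{dP_s}{1-\xi}\right)d\mu ,
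\]
where the integrand is $0$ at $s=0$. The inner integral is at least $1/2$ by \eqref{equation: beta tail}. Let $\ell(s)$ be the integer nearest to $s$, rounded down in case of a tie. From \eqref{equation: almost even} and the Cauchy--Schwarz inequality,
\begin{equation}\label{equation: integer}
\int_J|s-\ell(s)|\,d\mu\le C\sqrt n\,e^{-5\delta n}\le Ce^{-4\delta n}.
\end{equation}
On $I$ we have $\ell(s)=0$ and $\lambda\le ns$. This proves the first assertion.

\emph{Step 4: Fourier coefficients.} Put
\[
B(w)=\int_Jw^{\ell(s)}\kappa_\lambda(w)\,d\mu=\sum_{l\ge0}b_lw^l .
\]
For $|\operatorname{Re}t|\le1$ and $|\operatorname{Im}t|\le\pi$, we have
\[
|e^{-st}-e^{-\ell(s)t}|\,|\kappa_\lambda(e^{-t})|\le C|s-\ell(s)|e^{2\delta n}.
\]
By \eqref{equation: integer}, $|\tilde h(t)-B(e^{-t})|\le Ce^{-2\delta n}$ on this rectangle. By \eqref{equation: almost even}, $|B(w)-B(1/w)|\le Ce^{-2\delta n}$ on the circle $|w|=e$. Hence $|b_l|\le Ce^{-2\delta n-l}$ for $l\ge1$, and
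\[
h(t)=b_0+O(e^{-2\delta n})\quad(0\le t\le1/2),\qquad b_0=\int_I\kappa_\lambda(0)\,d\mu .
\]
Suppose $s\le1/2$. Then $(1-\xi)^{-s}=1+O(s)$ on $[0,\xi_0]$. Also $\int(1-\xi)^{-1}dP_s=(n+1)/(n-s)$ and $\int(1-\xi)^{-2}dP_s\le C$. With \eqref{equation: beta tail} this gives $\kappa_\lambda(0)=(n+1)/n+O(s)+O(e^{-2\delta n})$. The second assertion now follows from \eqref{equation: integer}.
\end{proof}

\subsection{Small Eigenvalues}
The negative curvature of the target enters through the next lemma.

\begin{lem}\label{lemma: hardy}
We have $\int\lambda^{-1}d\nu_A\le4n$.
\end{lem}
\begin{proof}
Fix $x$, and move $f(x)$ to $0$. For tangent vectors $v$ at $0$ and $w$ at $p\in\BB^m$, the number $\langle d\iota(v),d\iota(w)\rangle$ is the Euclidean product $\langle v,w\rangle$. The Euclidean norm of $w$ is at most $(1-|p|^2)^{1/2}$ times its hyperbolic norm. Hence
\[
0\le\langle A(x),A(y)\rangle\le u(x)u(y)e^{-D_f(x,y)} .
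\]
Put $\chi(y)=e^{-D_f(x,y)/2}$. The hyperbolic norm of $\partial\log(1-|p|^2)$ is $|p|<1$, so $|\partial_yD_f|^2\le u(y)$. Thus
\[
-\Delta\chi=\bigl(\tfrac12u-\tfrac14|\partial_yD_f|^2\bigr)\chi\ge\tfrac14u\chi ,
\]
and $\langle A(x),A(y)\rangle\le-4n\,\Delta\chi(y)$. The function $\chi$, its gradient and its Laplacian are bounded. So for every $R>0$,
\[
\int_0^R\langle A(x),(e^{r\Delta}A)(x)\rangle\,dr\le4n\bigl(\chi(x)-(e^{R\Delta}\chi)(x)\bigr)\le4n .
\]
Take the mean over $x$ and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: homothety}]
We may assume that $f$ is not constant. The total mass of $\nu$ is $a=\EE(u^2+|\eta|^2)\le n(n+1)$, and $Q''(0)=2a/(n(n+1))$. By Lemmas \ref{lemma: even} and \ref{lemma: spectral}, Proposition \ref{proposition: even} applies to $\mu=\nu/a$ and $q=Q/Q''(0)$. Since $h(0)=1$, we get
\begin{equation}\label{equation: mass}
\nu(I)=\frac{n}{n+1}a+O(e^{-cn}),\qquad Q''(t)=Q''(0)+O(e^{-cn})\quad(0\le t\le1/2).
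\end{equation}
Here and below, powers of $n$ are absorbed by decreasing $c$.

By Lemma \ref{lemma: hardy} and the Cauchy--Schwarz inequality, $\nu_A(I)^2\le4n\int_I\lambda\,d\nu=O(e^{-cn})$. So $\nu(I)\le\EE u^2+O(e^{-cn})$. Let $\eta_0=\eta-u\omega/n$, so that $|\eta|^2=u^2/n+|\eta_0|^2$. Comparing with \eqref{equation: mass}, we find $\EE|\eta_0|^2=O(e^{-cn})$.

The Hodge index theorem for the classes of $\eta$ and $\omega$ says that $\EE(u^2-|\eta|^2)\le n(n-1)\tau^2$. Equivalently, $(1-1/n)\Var u\le\EE|\eta_0|^2$. This proves the first assertion.

It follows that $a=n(n+1)\tau^2+O(e^{-cn})$. By \eqref{equation: mass}, $Q(t)=\tau^2t^2+O(e^{-cn})$ on $[0,1/2]$. Lemma \ref{lemma: first moment} shows that $[(D_f-\tau D)^2]=Q-\tau^2t^2$, which gives the second assertion.
\end{proof}

\section{Taylor Coefficients}\label{section: taylor}
In this section we prove two pointwise inequalities for the polynomials $M_j$, and use one of them to exclude intermediate values of $\tau$. From now on,
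\[
k=\lceil n^{1/13}\rceil,\qquad\theta=2k/n .
\]
We have $m\le e^k$ by Condition \ref{condition}. As $n\to\infty$, uniformly in $m$,
\begin{equation}\label{equation: sizes}
k^{12}/n\to0,\qquad mk^{14}\theta^k\to0,\qquad \theta^{-k}=e^{o(n)} .
\end{equation}

\subsection{Two Inequalities}
We use two inner products on polynomials in $z,\bar z$. The first, written $\langle\cdot,\cdot\rangle$ with norm $\|\cdot\|$, is that of $L^2(S)$ for the probability measure. The second is the Fischer product $\langle\cdot,\cdot\rangle_{\mathrm F}$, for which the monomials $z^\alpha\bar z^{\alpha'}$ are orthogonal with squared norm $\alpha!\,\alpha'!$. For this product, $\partial_j$ is adjoint to multiplication by $z_j$, and $\Delta_0$ is adjoint to multiplication by $|z|^2$.

A polynomial is \emph{harmonic} if it is killed by $\Delta_0$. If $H$ is harmonic of bidegree $(p,q)$, then
\begin{equation}\label{equation: harmonic}
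\Delta_0(|z|^{2j}H)=j(n+p+q+j-1)|z|^{2j-2}H,\qquad\|H\|_{\mathrm F}^2=(n)_{p+q}\|H\|^2 .
\end{equation}
The second formula holds because the Fischer norm of a harmonic polynomial is its $L^2$ norm for the standard complex Gaussian measure.

A polynomial $P$ of bidegree $(j,j)$ is uniquely $\sum_{p=0}^j|z|^{2(j-p)}P^{(p)}$, with $P^{(p)}$ harmonic of bidegree $(p,p)$; see \cite[Chapter 12]{Rud}. The summands are orthogonal for both products, and $P^{(0)}$ is the mean of $P$ on $S$. For two such polynomials, \eqref{equation: harmonic} gives
\begin{equation}\label{equation: fischer}
\langle P_1,P_2\rangle_{\mathrm F}=\sum_{p=0}^j(j-p)!\,(n)_{j+p}\,\langle P_1^{(p)},P_2^{(p)}\rangle .
\end{equation}
Put $w_p=(k+1-p)!\,(n)_{k+1+p}/(n)_{2k+1}$ for $0\le p\le k$. Then $w_k=1$ and $0<w_p\le\theta^{k-p}$.

\begin{prop}\label{proposition: two inequalities}
At every point of $\Gamma\bs G$, we have
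\begin{gather}
\sum_{p=0}^kw_p\langle M_k^{(p)},M_{k+1}^{(p)}\rangle\ge0,\label{equation: positivity}\\
(M_k^{(0)})^2\le6m\sum_{p=1}^k\theta^{k-p}\|M_k^{(p)}\|^2 .\label{equation: rank}
\end{gather}
\end{prop}
\begin{proof}
For holomorphic polynomials $P_1,P_2$, we have $\langle|P_1|^2,|P_2|^2\rangle_{\mathrm F}=|\langle P_1,P_2\rangle_{\mathrm F}|^2$. Both $|z|^2M_k$ and $M_{k+1}$ are sums of such squares, so their Fischer product is nonnegative. By \eqref{equation: fischer}, this is \eqref{equation: positivity}.

Let $P_1,\dots,P_m$ be the components of $f_{g,k}$. Then
\[
\|M_k\|_{\mathrm F}^2\ge\sum_i\|P_i\|_{\mathrm F}^4\ge\frac1m\Bigl(\sum_i\|P_i\|_{\mathrm F}^2\Bigr)^2=\frac{(n)_k^2}{m}(M_k^{(0)})^2 .
\]
By \eqref{equation: fischer}, the left side is at most $(n)_{2k}\sum_{p=0}^k\theta^{k-p}\|M_k^{(p)}\|^2$. We have $(n)_{2k}/(n)_k^2\le e^{k^2/n}\le3$. Since $3m\theta^k\le1/2$, the term $p=0$ can be absorbed, and \eqref{equation: rank} follows.
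\end{proof}

\subsection{Intermediate Values}
\begin{prop}\label{proposition: zero or one}
Under Condition \ref{condition}, we have $\tau(1-\tau)\le Ce^{-cn}$.
\end{prop}
\begin{proof}
Write $1-(1-x)^\tau=\sum_{j\ge1}c_jx^j$. Then $c_j\ge0$, $\sum c_j\le1$, and
\[
c_k=\frac{\tau(1-\tau)(2-\tau)\cdots(k-1-\tau)}{k!}\ge\frac{\tau(1-\tau)}{k^2}.
\]
Consider $W(x)=\sum_j(M_j-c_j)x^j$ as a function with values in $L^2((\Gamma\bs G)\times S)$. By \eqref{equation: parseval}, it is holomorphic on the unit disk, with norm at most $2$.

The value of $W(r^2)$ at $(g,\zeta)$ is the mean of $e^{-\tau D(0,z)}-e^{-D_f(g0,gz)}$ over the circle $\{z=a\zeta:|a|=r\}$. By Theorem \ref{theorem: homothety}, the norm of $W$ is $O(e^{-cn})$ on $[0,1/4]$. The logarithm of this norm is subharmonic. By the two constants theorem, the norm is $O(e^{-cn})$ on $|x|\le1/2$, with a smaller $c$. Cauchy's estimate gives $\EE\|M_k-c_k\|^2\le C4^ke^{-cn}$.

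By \eqref{equation: rank}, $M_k^{(0)}\le\sqrt{6m}\,\|M_k-c_k\|$. Also $|M_k^{(0)}-c_k|\le\|M_k-c_k\|$. Hence $c_k^2\le Cm4^ke^{-cn}$, and $k^4m4^k=e^{o(n)}$.
\end{proof}

\section{Main Calculation}\label{section: main}
In this section we prove a gap below the maximal value of $\tau$ and finish the proof of Theorem \ref{theorem: dichotomy}. Put
\[
\varepsilon=1-\tau,\qquad\beta=\omega-\eta,\qquad b=\tfrac1n\tr\beta .
\]
Then $0\le\beta\le\omega$, $0\le b\le1$ and $\EE b=\varepsilon$.

\begin{prop}\label{proposition: gap}
Under Condition \ref{condition}, if $\varepsilon\le\theta^k$, then $\varepsilon=0$.
\end{prop}

\subsection{Linearization}
The function
\[
\phi_g(z)=\log\frac{1-|f_g(z)|^2}{1-|z|^2}
\]
is a potential for $g^*\beta$, and $|f_g|^2=1-(1-|z|^2)e^{\phi_g}$. For $j\ge2$, let $L_j$ be the Taylor term of bidegree $(j,j)$ of $-(1-|z|^2)\phi_g$. Lemma \ref{lemma: first moment} gives $\EE\phi_g=-\varepsilon\log(1-|z|^2)$. Therefore
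\begin{equation}\label{equation: mean L}
\EE L_k^{(0)}=\frac{\varepsilon}{k(k-1)} .
\end{equation}

\begin{lem}\label{lemma: linearization}
For $j=k,k+1$, we have $\|M_j\|\le2b$ and $\|M_j-L_j\|\le Ck^5b^2$, where $b$ is evaluated at $g0$.
\end{lem}
\begin{proof}
For $\zeta\in S$, put $\beta(\zeta)=1-M_1(\zeta)$. This is a semipositive Hermitian form in $\zeta$ with mean $b$. Since $\int_S|\zeta_1|^{2l}\le l!/n^l$, diagonalization and Minkowski's inequality give $\int_S\beta(\zeta)^l\le l!\,b^l$. By \eqref{equation: parseval}, $0\le M_j(\zeta)\le\beta(\zeta)$. This proves the first bound. For the second, it is enough to show that $|M_j(\zeta)-L_j(\zeta)|\le Ck^5\beta(\zeta)^2$.

Fix $\zeta$ and put $v(x)=f_g(x\zeta)$ for $|x|<1$. Consider
\[
K(x,y)=\frac{1-\langle v(x),v(y)\rangle}{1-x\bar y}=1+\sum_{p,q\ge1}K_{pq}x^p\bar y^q .
\]
Multiplication by the row vector $v$ is a contraction from the $\CC^m$-valued Hardy space of the disk to the scalar one. Hence $K$ is a positive semidefinite kernel. Since $K_{pp}=1-\sum_{l\le p}M_l(\zeta)\le\beta(\zeta)$, we get $|K_{pq}|\le\beta(\zeta)$.

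On the bidisk $|x|,|y|\le1-1/k$, we thus have $|K-1|\le k^2\beta(\zeta)$. By the Schwarz lemma, the branch $\log K=\log(1-\langle v(x),v(y)\rangle)-\log(1-x\bar y)$ is bounded there by $2\log k$. Treating the cases $k^2\beta(\zeta)\le1/2$ and $k^2\beta(\zeta)>1/2$ separately, we obtain
\[
|K-1-\log K|\le Ck^5\beta(\zeta)^2
\]
on the bidisk. Now $M_j(\zeta)-L_j(\zeta)$ is the coefficient of $x^j\bar y^j$ in $-(1-x\bar y)(K-1-\log K)$. Cauchy's estimate completes the proof, as $(1-1/k)^{-2j}\le C$.
\end{proof}

We do not know that $b$ is small pointwise. The next lemma controls the cubic error terms without this information.

\begin{lem}\label{lemma: cubic}
We have $\EE b^3\le6\varepsilon^3+\frac{24}{n}\Var b$.
\end{lem}
\begin{proof}
The manifold $X$ is projective. The classes of $\omega$ and $\beta$ are nef, and they are real combinations of first Chern classes of line bundles. By the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz}, the sequence $\int_X\beta^j\wedge\omega^{n-j}$ is log-concave. Let $e_3\ge0$ be the third elementary symmetric function of the eigenvalues of $\beta$. It follows that $\EE e_3\le\binom n3\varepsilon^3$.

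The eigenvalues lie in $[0,1]$, so $|\beta|^2\le nb$. Newton's identity gives $6e_3\ge(nb)^3-3(nb)^2$. Where $nb\ge6$, we therefore have $b^3\le12e_3/n^3$. This region contributes at most $2\varepsilon^3$ to $\EE b^3$. Where $nb<6$, we have
\[
b^3\le4\varepsilon^3+4\max(b-\varepsilon,0)^3\le4\varepsilon^3+\frac{24}n(b-\varepsilon)^2 .\qedhere
\]
\end{proof}

\subsection{Eigenfunctions}
By Hodge theory, $\beta=\varepsilon\omega+\beta_0+\sqrt{-1}\,\partial\bar\partial\psi$. Here $\beta_0$ is a real harmonic $(1,1)$-form of trace zero, and $\psi$ is a smooth real function on $X$ of mean zero. Write $\psi=\sum_{\lambda>0}\psi_\lambda$, where $\lambda$ runs over the distinct eigenvalues and $\Delta\psi_\lambda=-\lambda\psi_\lambda$. This sum converges with all derivatives. On $\BB^n$, choose a real function $\psi_0$ with $\beta_0=\sqrt{-1}\,\partial\bar\partial\psi_0$. Then $\Delta\psi_0=0$, and
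\begin{equation}\label{equation: decomposition}
\phi_g=-\varepsilon\log(1-|z|^2)+\sum_{\lambda\ge0}\psi_\lambda\circ g+(\text{a pluriharmonic function}).
\end{equation}

For a function $\chi$ near $0$, let $\chi_{p,q}$ be its Taylor term of bidegree $(p,q)$. Let $H_{p,q}(\chi)$ be the harmonic polynomial congruent to $\chi_{p,q}$ modulo $|z|^2$. Put $H^\lambda_{p,q}=H_{p,q}(\psi_\lambda\circ g)$. This is a function on $\Gamma\bs G$ if $\lambda>0$ or $p,q\ge1$. Whenever it is defined, we write
\[
N_p^\lambda=\EE\|H^\lambda_{p,p}\|^2 .
\]
The coefficients of $H^\lambda_{p,q}$ arise from $g\mapsto\psi_\lambda(g0)$ by applying left invariant differential operators. So they are eigenfunctions of the Casimir operator, with eigenvalue a fixed nonzero multiple of $\lambda$. For $p\ge1$, it follows that
\begin{equation}\label{equation: orthogonal}
\EE\langle H^\lambda_{p,p},H^{\lambda'}_{p,p}\rangle=0\qquad(\lambda\ne\lambda').
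\end{equation}

The following formulas are a form of the classical relations in the spherical principal series \cite{JW}. We give a direct proof, which also covers $\lambda=0$.

\begin{lem}\label{lemma: eigenfunction}
\begin{enumerate}[(i)]
\item In the harmonic decomposition of $(\psi_\lambda\circ g)_{p+j,q+j}$, the summand of type $(p,q)$ is $R_j|z|^{2j}H^\lambda_{p,q}$. The numbers $R_j$ depend on $n,p,q,\lambda$, and are given by $R_0=1$ and
\[
(j+1)(n+p+q+j)R_{j+1}=(p+j)(q+j)R_j-\lambda\sum_{i\le j}R_i .
\]
\item If $\lambda>0$ or $p\ge1$, then
\[
N^\lambda_{p+1}=\left(\frac{\lambda+p(n+p)}{p+1}\right)^2\frac{(n+p-1)^2}{(n+2p-1)(n+2p)^2(n+2p+1)}\,N^\lambda_p .
\]
\end{enumerate}
\end{lem}
\begin{proof}
Put $\chi=\psi_\lambda\circ g$ and $H_{p,q}=H_{p,q}(\chi)$. We have $\Delta_0\chi=\calE\bar\calE\chi-\lambda\chi/(1-|z|^2)$. Comparing Taylor terms and using \eqref{equation: harmonic} gives (i). In particular, $R_1=(pq-\lambda)/(n+p+q)$.

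The complexified Lie algebra of $G$ contains the vector fields $Z_j=\partial_j-\bar z_j\bar\calE$ and $\bar Z_j=\bar\partial_j-z_j\calE$. The derivative of $g\mapsto H_{p,q}(\chi)$ along the left invariant field attached to $Z_j$ is $H_{p,q}(Z_j\chi)$, and likewise for $\bar Z_j$. From $(\bar Z_j\chi)_{p+1,q}=\bar\partial_j\chi_{p+1,q+1}-pz_j\chi_{p,q}$ and (i), we get
\[
H_{p+1,q}(\bar Z_j\chi)=\bar\partial_jH_{p+1,q+1}+(R_1-p)\left(z_jH_{p,q}-\frac{|z|^2\,\bar\partial_jH_{p,q}}{n+p+q-1}\right).
\]
Apply $\partial_j$ and sum over $j$. The first term disappears, and
\[
\sum_j\partial_jH_{p+1,q}(\bar Z_j\chi)=-\gamma_{p,q}H_{p,q},\qquad \gamma_{p,q}=\bigl(\lambda+p(n+p)\bigr)\frac{n+p-1}{n+p+q-1}.
\]
On the other hand, $\sum_jz_jH_{p,q}(Z_j\chi)\equiv(p+1)H_{p+1,q}$ modulo $|z|^2$. Suppose $\lambda>0$ or $p,q\ge1$. Integration by parts on $\Gamma\bs G$ yields
\begin{align*}
\gamma_{p,q}\,\EE\|H_{p,q}\|_{\mathrm F}^2&=-\sum_j\EE\langle H_{p+1,q}(\bar Z_j\chi),z_jH_{p,q}\rangle_{\mathrm F}\\
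&=\sum_j\EE\langle H_{p+1,q},z_jH_{p,q}(Z_j\chi)\rangle_{\mathrm F}=(p+1)\,\EE\|H_{p+1,q}\|_{\mathrm F}^2 .
\end{align*}
Use this for $q=p$ and $q=p+1$, and note that $H_{p,p+1}=\overline{H_{p+1,p}}$. Converting the norms by \eqref{equation: harmonic} gives (ii).
\end{proof}

Put $V=\sum_{\lambda\ge0}N_k^\lambda$. We now evaluate the inequalities of Proposition \ref{proposition: two inequalities} on the linear terms $L_j$. The sign in (i) below is the main point.

\begin{prop}\label{proposition: key calculation}
We have
\begin{enumerate}[(i)]
\item $\sum_{p=1}^kw_p\,\EE\langle L_k^{(p)},L_{k+1}^{(p)}\rangle\le-V/4$;
\item $\sum_{p=1}^k\theta^{k-p}\,\EE\|L_k^{(p)}\|^2\le9V$;
\item $\Var b\le4k^2V$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\sigma=\lambda/n$. For $1\le p<k$, the factor in Lemma \ref{lemma: eigenfunction}(ii) is at least
\[
\left(\frac{\sigma+p}{p+1}\right)^2(1+\theta)^{-4}.
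\]
Since $(1+\theta)^{4k}\le2$, we obtain
\begin{equation}\label{equation: norms}
N_1^\lambda\le2k^2N_k^\lambda,\qquad(1+\sigma)^{2(k-p)}N_p^\lambda\le2k^{2(k-p)}N_k^\lambda\quad(1\le p\le k).
\end{equation}
We have $b=\varepsilon-\sum_{\lambda>0}\sigma\psi_\lambda$, so $\Var b=\sum_{\lambda>0}\sigma^2N_0^\lambda$. The case $p=0$ of Lemma \ref{lemma: eigenfunction}(ii) is $N_1^\lambda=\frac{n-1}{n+1}\sigma^2N_0^\lambda$. This proves (iii).

For $1\le p\le k$ and $j=k,k+1$, \eqref{equation: decomposition} gives
\[
L_j^{(p)}=-\sum_\lambda(R_{j-p}-R_{j-p-1})H^\lambda_{p,p}.
\]
Here $R_{-1}=0$, and the $R_l$ are those of Lemma \ref{lemma: eigenfunction}(i) with $q=p$. Since $k^2\le n$, induction on $l$ shows that $|R_l|\le(1+\sigma)^l$ for $p+l\le k+1$.

For $p=k$, we have $1-R_1=1+(\lambda-k^2)/(n+2k)\ge(1+\sigma)/2$. Put $V'=\sum_\lambda(1+\sigma)N_k^\lambda$, which is finite because $\psi$ is smooth. By \eqref{equation: orthogonal},
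\[
\EE\langle L_k^{(k)},L_{k+1}^{(k)}\rangle=-\sum_\lambda(1-R_1)N_k^\lambda\le-V'/2 .
\]
For $1\le p<k$, \eqref{equation: orthogonal} and \eqref{equation: norms} give
\[
w_p\bigl|\EE\langle L_k^{(p)},L_{k+1}^{(p)}\rangle\bigr|\le4\theta^{k-p}\sum_\lambda(1+\sigma)^{2(k-p)+1}N_p^\lambda\le8(\theta k^2)^{k-p}V' .
\]
Since $\theta k^2\to0$, these terms add up to at most $V'/4$. As $V'\ge V$, we get (i). In the same way, $\theta^{k-p}\EE\|L_k^{(p)}\|^2\le8(\theta k^2)^{k-p}V$ for $1\le p\le k$, which gives (ii).
\end{proof}

\subsection{The Gap}
\begin{proof}[Proof of Proposition \ref{proposition: gap}]
By Lemma \ref{lemma: linearization}, the term $p=0$ of \eqref{equation: positivity} is at most $4\theta^kb^2$. In the remaining terms, replace $M_k,M_{k+1}$ by $L_k,L_{k+1}$. Since $w_p\le1$ and $b\le1$, the same lemma bounds the total error by $Ck^{10}b^3$. Taking the mean and using Proposition \ref{proposition: key calculation}(i), we obtain
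\[
V\le C\theta^k\,\EE b^2+Ck^{10}\,\EE b^3 .
\]
Proposition \ref{proposition: key calculation}(iii) and Lemma \ref{lemma: cubic} give
\[
\EE b^2\le\varepsilon^2+4k^2V,\qquad\EE b^3\le6\varepsilon^3+\frac{96k^2}{n}V .
\]
By \eqref{equation: sizes}, the terms containing $V$ can be absorbed on the left. Since $\varepsilon\le\theta^k$, we conclude that
\begin{equation}\label{equation: final bounds}
V\le Ck^{10}\theta^k\varepsilon^2,\qquad\EE b^2\le2\varepsilon^2,\qquad\EE b^4\le\EE b^3\le C\theta^k\varepsilon^2 .
\end{equation}

Next apply \eqref{equation: rank}. With Lemma \ref{lemma: linearization}, Proposition \ref{proposition: key calculation}(ii) and \eqref{equation: final bounds}, it gives
\[
\EE\bigl((M_k^{(0)})^2\bigr)\le12m\bigl(9V+Ck^{10}\,\EE b^4\bigr)\le Cmk^{10}\theta^k\varepsilon^2 .
\]
On the other hand, \eqref{equation: mean L} and Lemma \ref{lemma: linearization} give
\[
\EE M_k^{(0)}\ge\frac{\varepsilon}{k(k-1)}-Ck^5\,\EE b^2\ge\frac{\varepsilon}{2k^2}.
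\]
Hence $\varepsilon^2\le Cmk^{14}\theta^k\varepsilon^2$. By \eqref{equation: sizes}, this forces $\varepsilon=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: dichotomy}]
By Proposition \ref{proposition: zero or one}, either $\tau\le Ce^{-cn}$ or $1-\tau\le Ce^{-cn}$. In the first case we remove $C$ by decreasing $c$ and increasing $n_0$. In the second case $1-\tau\le\theta^k$ by \eqref{equation: sizes}. Then $\tau=1$ by Proposition \ref{proposition: gap}, and $f$ is standard by Lemma \ref{lemma: first moment}.
\end{proof}

\section{Discrete Representations}\label{section: discrete}
In this section we rule out the second case of Theorem \ref{theorem: dichotomy} for discrete faithful representations, by comparing growth rates of orbits.

\begin{prop}\label{proposition: growth}
Assume items (i) and (ii) of Condition \ref{condition}. If $\rho$ is injective with discrete image, then $\tau\ge n/m$.
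\end{prop}
\begin{proof}
Fix $\tau'>\tau$ and a relatively compact fundamental domain $\Omega$ for $\Gamma$. In this proof, the positive constants $C_i$ may depend on all the data except the radius $R\ge1$.

By Lemma \ref{lemma: first moment} and Markov's inequality, the pairs at any given distance satisfy $D_f\le\tau'D$ with probability at least $1-\tau/\tau'$. A ball of radius $R$ in $\BB^n$ has volume comparable to $e^{2nR}$. So the set
\[
\{(x,y)\in\Omega\times\BB^n:\ d(x,y)\le R,\ D_f(x,y)\le\tau'D(x,y)\}
\]
has volume at least $C_1e^{2nR}$. It therefore meets $\Omega\times\gamma\Omega$ for at least $C_2e^{2nR}$ elements $\gamma\in\Gamma$.

On this set $d(f(x),f(y))\le\tau'R+\log2$. Hence each such $\gamma$ satisfies $d(0,\rho(\gamma)0)\le\tau'R+C_3$. Since $\rho$ is injective with discrete image, volume comparison in $\BB^m$ bounds the number of these elements by $C_4e^{2m\tau'R}$. Letting $R\to\infty$ gives $n\le m\tau'$.
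\end{proof}

We now increase $n_0$ so that $n\exp(-n^{1/13})>e^{-cn}$ for $n\ge n_0$, with $c$ as in Theorem \ref{theorem: dichotomy}. That theorem and Proposition \ref{proposition: growth} give the following.

\begin{cor}\label{corollary: standard}
Assume Condition \ref{condition} and $n\ge n_0$. If $\rho$ is injective with discrete image, then $f$ is standard.
\end{cor}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
Choose a torsion-free normal subgroup $\Gamma'\subset\Gamma$ of finite index. Then $\rho$ is injective on $\Gamma'$. A discrete subgroup of $\PU(m,1)$ fixing a boundary point is virtually nilpotent, so $\rho(\Gamma')$ fixes no boundary point. This implies that there is a $\Gamma'$-equivariant harmonic map $f\colon\BB^n\to\BB^m$; see \cite{Cor,Lab}.

The induced map $\Gamma'\bs\BB^n\to\rho(\Gamma')\bs\BB^m$ is a homotopy equivalence. It is thus nonzero on $H^{2n}(\,\cdot\,,\RR)$, and has real rank $2n$ at some point. A harmonic map from a compact K\"ahler manifold to a complex hyperbolic manifold, with real rank at least $4$ at some point, is holomorphic or antiholomorphic; see \cite{Siu1,CT}. After complex conjugation of the target if necessary, $f$ is holomorphic. By Corollary \ref{corollary: standard}, it is standard.

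The image of $f$ is the convex hull of the limit set of $\rho(\Gamma')$, so $\rho(\Gamma)$ preserves it. For $\gamma\in\Gamma$, the automorphisms $\gamma$ and $f^{-1}\rho(\gamma)f$ of $\BB^n$ induce the same conjugation on $\Gamma'$. The centralizer of $\Gamma'$ in $G$ is trivial, so they are equal. Hence $f$ is $\Gamma$-equivariant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary: maps}]
For (i), pass to a torsion-free lattice $\Gamma$. Replace $\BB^m$ by its intersection with the complex affine span of $f(\BB^n)$, which every $\alpha$ preserves. The fixed set of an automorphism of a ball is empty or an affine section \cite[\S2.4]{Rud}. So $\alpha$ is now determined by $\gamma$, and $\gamma\mapsto\alpha$ is a homomorphism $\rho$. Since $f$ is proper, the orbit map $\gamma\mapsto\rho(\gamma)f(0)$ is proper. Thus $\rho$ is injective with discrete image, and Corollary \ref{corollary: standard} applies.

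For (ii), apply Corollary \ref{corollary: standard} to the lift of the map to the universal covers.
\end{proof}

\end{document}
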